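# The global $\mathrm U_n(D)$-distinction problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a quadratic extension of number fields and let $H$ be any inner form of $\mathrm{Sp}_{2n}$, for example $\mathrm{SL}_1(D)$. We classify the $H$-distinguished cuspidal representations of $H(\mathbb A_E)$ that have a regular tempered Satake parameter at one inert place. Such a representation is distinguished exactly when its components lie in local packets attached to a single descent of its parameter to $F$. We also decompose the period according to these descents and prove an Euler product formula for each summand. No Whittaker model or supercuspidal component is assumed.

**Keywords.** Galois periods, quaternionic Hermitian groups, relative trace formula

**MSC.** 11F67 · 11F70 · 11F72

**Contents.** 1. Introduction. 2. The Relative Trace Formulas. 3. Proof of Theorems 1.3–1.5.

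## 1. Introduction

A basic problem about a period integral is to find the cuspidal representations on which it is nonzero. Let $E/F$ be a quadratic extension of number fields with character $\eta$, and put $\mathbb A=\mathbb A_F$. Let $D$ be a quaternion algebra over $F$, possibly split. Let $H$ be the isometry group of a Hermitian $D$-space of rank $n$; these groups are the inner forms of $\mathrm{Sp}_{2n}$. Put $G=R_{E/F}H_E$ and $[H]=H(F)\backslash H(\mathbb A)$. A cuspidal representation $\pi$ of $G(\mathbb A)$ is *distinguished* if
$$\mathcal P(\varphi)=\int_{[H]}\varphi(h)\,dh$$
is nonzero for some $\varphi\in\pi$.

For pure inner forms of quasi-split groups, Prasad's conjecture [Pr] describes the local invariant forms through the descents of the Langlands parameter from $E$ to $F$. Lu [Lu] computed the local multiplicities for the non-pure inner form $\mathrm{SL}_1(D)$, and they can exceed one. So $\mathcal P$ need not factorize. The conjectures of Sakellaridis and Venkatesh [SV, §17] suggest that it is a sum of Euler products indexed by the descents. In rank one there is the following result of Anandavardhanan and Prasad.

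**Theorem 1.1** ([AP1]). *Let $\pi$ be a cuspidal representation of $\mathrm{SL}_2(\mathbb A_E)$ in the restriction of a $\mathrm{GL}_2(\mathbb A)$-distinguished cuspidal representation. Then $\pi$ is distinguished if and only if it is generic for a character of $\mathbb A_E/(E+\mathbb A)$.*

They also showed that local distinction at every place does not imply distinction for $\mathrm{SL}_1(D)$ [AP2, Proposition 9.3]. A general criterion must therefore be finer than local distinction. It must also apply to representations without Whittaker models.

*Remark 1.2.* Quaternionic periods on $\mathrm{GL}_2$ were studied in [JL] and [FH]. Getz and Wambach [GW] proposed comparing Galois periods on a classical group with a pair of periods on $\mathrm{GL}_N$. For unitary groups, under local hypotheses, they found a distinguished member in a near equivalence class. For $p$-adic groups, Beuzart-Plessis [BP] compared stable multiplicities between inner forms. Beuzart-Plessis and Wan [BW] computed the total multiplicity of certain discrete packets of classical groups.

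Put $N=2n+1$. A *parameter* is an isobaric representation $\psi=\tau_1\boxplus\dots\boxplus\tau_m$ of $\mathrm{GL}_N(\mathbb A)$ with trivial central character, where the $\tau_i$ are distinct, unitary and cuspidal, and each $L^S(s,\tau_i,\mathrm{Sym}^2)$ has a pole at $s=1$. Its base change is written $\psi_E$.

Fix a finite place $v$ of odd residual characteristic that is inert in $E$ and splits $D$. Call a Satake parameter *regular* if it has $N$ distinct eigenvalues of absolute value one. We say that:

- $\pi$ is *$v$-regular* if $\pi_v$ is unramified with regular parameter;
- $\psi$ is *$v$-regular* if $\psi_v$ is unramified and the square of its Satake parameter $c_v(\psi)$ is regular;
- $\psi$ is a *descent* of $\pi$ if $\psi_E$ and $\pi$ have the same Satake parameters at $v$ and at almost all places that split in $E$.

Put $X_w=G(F_w)/H(F_w)$. In §2.5 we attach to $\psi_w$ a distribution $J_{\psi_w}$ on Hermitian forms of rank $N$. For $w\ne v$, its transfer is an invariant sesquilinear form $B_{\psi_w}$ on $C_c^\infty(X_w)$; see (3.4), where $B_{\psi_v}$ is also defined. If $B_{\psi_w}$ is a nonzero multiple of a positive semidefinite form, let $\Sigma(\psi_w)$ be the set of irreducible subrepresentations of the associated Hilbert space. Otherwise put $\Sigma(\psi_w)=\emptyset$.

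This imitates the definition of an $L$-packet by a twisted character. The set $\Sigma(\psi_w)$ depends only on local data, and $\Sigma(\psi_v)$ consists of the unramified representation with parameter $c_v(\psi)^2$.

**Theorem 1.3.** *Let $\pi=\otimes\pi_w$ be an irreducible unitary $v$-regular representation of $G(\mathbb A)$. The following are equivalent.*

*(i) $\pi$ is isomorphic to a distinguished cuspidal representation.*

*(ii) There is a $v$-regular parameter $\psi$ such that $\pi_w\in\Sigma(\psi_w)$ for every place $w$.*

*Any such $\psi$ is a descent of $\pi$.*

This follows from a formula for the period. For $f\in C_c^\infty(G(\mathbb A))$ put $f^\flat(g)=\int_{H(\mathbb A)}f(gh)\,dh$. An invariant form $Q$ on $\pi$ defines an equivariant map $Q^\vee$ to $\pi$ by
$$\langle\varphi,Q^\vee(f^\flat)\rangle=\int\overline{f(g)}\,Q(\pi(g)^{-1}\varphi)\,dg .$$

**Theorem 1.4.** *(i) On a $v$-regular cuspidal representation $\pi$ there is a canonical decomposition $\mathcal P=\sum_\psi\mathcal P_\psi$ into $H(\mathbb A)$-invariant forms, indexed by the descents of $\pi$. One has $\mathcal P\neq0$ if and only if some $\mathcal P_\psi\ne0$.*

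*(ii) Let $\psi$ be a $v$-regular parameter and $S$ a sufficiently large finite set of places. For factorizable $\Phi_1,\Phi_2$ that are characteristic functions of the integral points outside $S$,*
$$\sum_\pi\langle\mathcal P_\psi^\vee\Phi_1,\mathcal P_\psi^\vee\Phi_2\rangle
=C\,\frac{L^S(1,\psi,\wedge^2\otimes\eta)}{L^S(1,\psi,\wedge^2)}\prod_{w\in S}B_{\psi_w}(\Phi_{1,w},\Phi_{2,w}).$$
*Here $\pi$ runs over the summands with descent $\psi$ in an orthogonal decomposition of the cuspidal spectrum. For fixed measures and additive characters, $C\ne0$ depends only on $S$ and the degrees of the $\tau_i$.*

**Theorem 1.5.** *Let $\psi$ be a $v$-regular parameter. Suppose that every place $w$ where $D$ ramifies is finite, inert and of odd residual characteristic, and that $\psi$ is $w$-regular there. Then $\psi$ is a descent of a distinguished cuspidal representation.*

Three limitations should be stated. A regular place need not exist, although it usually does for cohomological parameters (Remark 3.4). We do not describe $\Sigma(\psi_w)$ by component group characters at every non-split place; Corollary 3.3 gives cases where it is explicit. Finally, we do not compute $C$ or identify $B_{\psi_w}$ with the Plancherel density of [SV].

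The proof follows the proposal of [GW], with two new ingredients. First, a family of Cayley transforms reduces the transfer and the fundamental lemma to ordinary twisted endoscopy. Second, Iwahori-fixed functions at $v$ make both trace formulas elliptic, stable and convergent, and still detect every period. Cayley transforms and spectral separation at split places occur in [Zh]. The removal of constant terms by a Hecke operator is in the spirit of [LV]. Theorems 1.3–1.5 do not use Arthur's classification.

In §2 we construct the test functions and recall the results on $\mathrm{GL}_N$ that we need. In §3 we compare the trace formulas and prove the theorems. We end with a table of the local packets.

## 2. The Relative Trace Formulas

Fix Haar measures that give the standard maximal compact subgroups volume one almost everywhere. The set $S$ always contains $v$, the archimedean places, the exceptions to this normalization, the places where $E$ or $H$ ramifies, and those of small residual characteristic. Outside $S$, the characteristic function of the integral points is written $\mathbf 1$.

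### 2.1. Symmetric spaces

Let $X=\{x\in G:x\bar x=1\}$, with $g\cdot x=gx\bar g^{-1}$. Then $X_w$ is the orbit of $1$ in $X(F_w)$. It is all of $X(F_w)$ if $w$ is finite or $D_w$ is split. Otherwise we extend functions on it by zero.

Put $G'=R_{E/F}\mathrm{PGL}_N$ and $H'=\mathrm{PGL}_N$. Let $Y$ be the space of nondegenerate Hermitian $N\times N$ matrices modulo scalars, with $g\cdot y=gyg^*$, where $g^*={}^t\bar g$. Let $R=\{r\in G':r\bar r=1\}=G'/H'$. Since $N$ is odd, $R$ has one rational orbit, locally and globally.

Let $\mathcal C$ be the affine space over $F$ of monic palindromic polynomials of degree $2n$. For $x\in X$, let $p_x\in\mathcal C$ be its reduced characteristic polynomial. For $y\in Y$, write the characteristic polynomial of $y\,{}^ty^{-1}$ as $(t-1)p_y(t)$.

If $p$ is separable, the fibres $X_p$ and $Y_p$ are closed geometric orbits of $H$ and $H'$. In both cases the stabilizer is the torus
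$$T_p=\{k\in E[t]/(p):\ k(t)k(t^{-1})=1,\ \bar k(t^{-1})=k(t)\}.$$
The embedding $T_p\to H'$ lifts to $\mathrm{GL}_N$.

The stable orbital integral $SO(p,\Phi)$ is the sum of the orbital integrals over the $F_w$-orbits in the fibre. We use the same measure on $T_p(F_w)$ for both spaces. Functions on $X(F_w)$ and $Y(F_w)$ *match* if their stable orbital integrals agree for all separable $p$.

For $\Phi_1$ on $X$ and $\Phi_2=f^\flat$, put
$$(\Phi_1\star\Phi_2)(x)=\int_G\overline{f(g)}\,\Phi_1(g\cdot x)\,dg .$$
We take $f$ supported above the support of $\Phi_2$. The $H$-orbital integrals of this function are the $G$-orbital integrals of $\Phi_1\otimes\overline{\Phi_2}$. The same construction applies to $\Phi_1$ on $Y$ and $\Phi_2$ on $R$. By Dixmier–Malliavin, every test function is a finite sum of such products.

### 2.2. Transfer

Let $\mathrm{Bil}$ be the space of nondegenerate bilinear forms of rank $N$ modulo scalars. It is twisted $\mathrm{PGL}_N$, and its principal endoscopic group is $\mathrm{Sp}_{2n}$. The transfer factor is $1$ [W2], and the two Weyl discriminants agree up to a constant. So endoscopic matching between $H$ and $\mathrm{Bil}$ means equality of stable orbital integrals over $\mathcal C$.

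**Theorem 2.1.** *(a) Every function in $C_c^\infty(H(F_w))$ matches one in $C_c^\infty(\mathrm{Bil}(F_w))$. The converse holds if $H$ is split at $w$.*

*(b) For $w\notin S$, spherical functions match under the homomorphism $b$ dual to $\mathrm{SO}_N(\mathbb C)\subset\mathrm{SL}_N(\mathbb C)$.*

Part (a) combines the existence of transfer [Ng, W1, Sh] with its surjectivity onto the stable orbital integrals of $\mathrm{Sp}_{2n}$ ([MW2, I.4.11], [Ar, Corollary 2.1.2]). Part (b) is [LMW].

**Lemma 2.2.** *Every function in $C_c^\infty(X_w)$ matches one in $C_c^\infty(Y(F_w))$, and conversely if $D_w$ is split. For $w\notin S$, the functions $\mathbf 1$ match. If moreover $w$ splits in $E$, then $b(\mathsf T)\mathbf 1$ matches $\mathsf T\mathbf 1$ for every spherical Hecke operator $\mathsf T$ of $G'(F_w)$.*

*Proof.* At a split place, $X=H$ and $Y=\mathrm{Bil}$, so this is Theorem 2.1. Suppose $E_w$ is a field. For $\zeta=\bar a/a\neq\pm1$ with $a\in E_w^\times$, define
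$$x\mapsto(x+\zeta)(1+\zeta x)^{-1},\qquad y\mapsto a(y+\zeta\,{}^ty).$$
The first expression is Galois invariant and is inverted by the adjoint involution, so it lies in $H(F_w)$. Its inverse is obtained by replacing $\zeta$ by $-\zeta$. The second map is a linear bijection from Hermitian matrices to $M_N(F_w)$. It transforms $y\,{}^ty^{-1}$ by the same fractional linear map.

We obtain equivariant isomorphisms from the parts of $X$ and $Y$ above $\{p(-\zeta)\ne0\}$ to the parts of $H$ and $\mathrm{Bil}$ above $\{p(\zeta)\neq0\}$. They cover the same isomorphism of open subsets of $\mathcal C$, and they respect the identification of stabilizers.

The sets $\{p(-\zeta)\ne0\}$ cover $\mathcal C(F_w)$. By a partition of unity, we may assume that the given function is supported above one of them. Transport it, apply Theorem 2.1(a), multiply by a cutoff pulled back from $\{p(\zeta)\ne0\}$, and transport back. This proves both transfer statements.

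Now let $w\notin S$. If $p$ is not integral, both stable orbital integrals of $\mathbf 1$ vanish. Otherwise choose $\zeta$ so that $\zeta^2-1$ and $p(-\zeta)$ are units. This is possible because $q_w+1>2n+2$. On the fibres over $p$, both maps and their inverses then preserve integrality. Apply Theorem 2.1(b). ∎

### 2.3. Iwahori-fixed functions

In §§2.3–2.4 all fields, groups and spaces are local at $v$. Let $\varpi$ be a uniformizer of $F$, let $q$ be its residue cardinality, and let $\mathfrak p\subset\mathcal O$ be the maximal ideal and ring of integers of $E$.

Write $G=\mathrm{Sp}_{2n}(E)$ for an antidiagonal form $J$. If $\delta$ is a unit of trace zero, then $x\mapsto\delta xJ^{-1}$ takes $X$ to Hermitian symplectic similitudes of a fixed unit multiplier. Units are norms. After a change of basis, $X$ is therefore the set of Hermitian matrices in $G$, with action $gxg^*$.

In either $G$ or $G'$, let $T$ be the diagonal torus and $W$ the Weyl group. Let $U$ and $U^+$ be the lower and upper unipotent subgroups, and put $I=U(\mathcal O)T(\mathcal O)U^+(\mathfrak p)$. For $\mu$ in $\Lambda=\mathbb Z^n$ or in $\Lambda'=\mathbb Z^N/\mathbb Z(1,\dots,1)$, put respectively
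$$t_\mu=\mathrm{diag}(\varpi^{-\mu_1},\dots,\varpi^{-\mu_n},\varpi^{\mu_n},\dots,\varpi^{\mu_1}),\qquad t_\mu=\mathrm{diag}(\varpi^{-\mu_1},\dots,\varpi^{-\mu_N}).$$
Write $\mu>0$ if the absolute values of the entries strictly decrease.

Put $\rho=(n,\dots,1)$ and $\rho'=(n,\dots,-n)$. Define $\nu:\Lambda'\to\Lambda$ by $\nu(\mu)_i=\mu_i-\mu_{N+1-i}$. Write $|\mu|$ for $\langle\rho,\mu\rangle$ or $\langle\rho',\mu\rangle$, so that $|\nu(\mu)|=|\mu|$. We view $\hat T=\mathrm{Hom}(\Lambda,\mathbb C^\times)$ as a group of characters of $\Lambda'$ through $\nu$.

Let $\vartheta_a$ be Bernstein's elements, equal to $q^{-2|a|}[It_aI]$ for dominant $a$. The $I$-fixed vectors of a smooth representation are isomorphic to the $T(\mathcal O)$-fixed vectors of its normalized Jacquet module along $U$, and $\vartheta_a$ acts there as $t_a$. Put $\mathsf W=[Iw_0I]$, with $w_0$ the long Weyl element.

For $\mu>0$ we have
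$$I\cdot t_\mu=U(\mathcal O)T(\mathcal O)\cdot t_\mu,\qquad I\cdot x=U^+(\mathfrak p)T(\mathcal O)\cdot x,\tag{2.1}$$
where $x=t_{-\mu}\in X$, or $x=t_{-\mu}w_0\in R$ with $w_0\mu=-\mu$.

To see the first identity, write $k\cdot t_\mu=k\theta(k)^{-1}t_\mu$. The involution $\theta$ exchanges $U$ and $U^+$, and it sends $U^+(\mathfrak p)$ into $U(\mathcal O)$. For $k\in U^+(\mathfrak p)$, uniqueness of the Iwahori factorization gives $k\theta(k)^{-1}=u\,t\,\theta(u)^{-1}$, with $u\in U(\mathcal O)$ and $t\theta(t)=1$. By Lang's theorem, $t=t'\theta(t')^{-1}$ with $t'\in T(\mathcal O)$. The second identity is proved with $U$ and $U^+$ exchanged.

Put $\phi_\mu=(-q)^{-|\mu|}1_{I\cdot t_\mu}$. Coset decompositions and (2.1) give
$$\vartheta_a\phi_\mu=\phi_{\mu+2a}\quad(\mu,\ \mu+2a>0),\qquad \mathsf W\,1_{I\cdot t_{-\mu}}=1_{I\cdot t_\mu}\ \text{ on }X.\tag{2.2}$$

Define central elements of the two Iwahori–Hecke algebras by
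$$z_0'=\prod_\alpha(1-\vartheta_{\alpha^\vee})^k,\qquad z_0=\nu(z_0'),\qquad z'=z_0'^2,\qquad z=z_0^2 .$$
Here $\alpha$ runs over the roots of $\mathrm{PGL}_N$, and $k$ exceeds the number of $TU$-orbits on $X$ and on $Y$. These elements are self-adjoint. They are nonzero exactly at parameters with $N$ distinct eigenvalues.

**Lemma 2.3.** *Let $X^\circ=U\cdot(X\cap T)$. Then $z_0$ kills the $T(\mathcal O)$-fixed part of the Jacquet module of $C_c^\infty(X\setminus X^\circ)$.*

*Let $\Phi\in z_0C_c^\infty(X)^I$, let $P=MU_P$ be a standard parabolic, and let $x\notin U_P\cdot(X\cap M)$. Then every translate of $\Phi$ has integral zero over $U_P\cdot x$. Both statements also hold for $Y$ and $z_0'$.*

*Proof.* Each $TU$-orbit has a monomial representative $x$. Its Weyl element $\sigma$ is an involution, trivial exactly for the orbits in $X^\circ$. The orbit contributes $\mathrm{ind}_{T_x}^T1$ to the normalized Jacquet module, because the modulus of $T_x$ on $U_x$ is the square root of its modulus on $U$ [LR, §4]. If $\sigma\ne1$, it negates a coroot $\alpha^\vee$. Then $t_{\alpha^\vee}\in T_x$, so $1-\vartheta_{\alpha^\vee}$ kills this contribution. This proves the first statement.

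Let $V$ be the representation generated by $C_c^\infty(X)^I$. Consider the image of $z_0V$ in the $U_P$-coinvariants of $C_c^\infty(X\setminus U_P\cdot(X\cap M))$. It is a representation of $M$ generated by Iwahori-fixed vectors. Its Jacquet module vanishes by the first statement, so it is zero. ∎

Let $\ell$ be an equivariant map from $C_c^\infty(X)$ or $C_c^\infty(Y)$ to an irreducible Iwahori-spherical representation whose parameter has distinct eigenvalues. The $\vartheta_a$ act semisimply on the target. By (2.2),
$$\ell(\phi_\mu)=\sum_\xi\xi(\mu)\,\ell_\xi\qquad(\mu>0),$$
where $\xi$ runs over characters of the lattice and $\vartheta_a\ell_\xi=\xi^2(a)\ell_\xi$. The $\xi$ with $\ell_\xi\ne0$ are the *exponents* of $\ell$.

**Lemma 2.4.** *Let $\pi$ be the irreducible unramified principal series of $G$ with regular parameter $c$. Then $\mathrm{Hom}_G(C_c^\infty(X),\pi)$ has a basis $\ell^d$ indexed by the $2^n$ Weyl orbits $d\subset\hat T$ with $d^2=c$. The set of exponents of $\ell^d$ is exactly $d$.*

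*Proof.* Fix $\chi\in c$. Frobenius reciprocity and Lemma 2.3 identify this space with $\mathrm{Hom}_T(C_c^\infty(X\cap T),\chi)$. Thus $\ell\mapsto(\ell_\xi)_{\xi^2=\chi}$ is a bijection onto a sum of $2^n$ lines. It remains to show that the exponents of any $\ell$ are stable under each simple reflection $\sigma$.

Pass to the Jacquet module for the corresponding Levi subgroup $M$. Restrict $\ell$ to $C_c^\infty(X\cap M)$ and project to one principal series of $M$. After dropping factors $\mathrm{GL}_1$, we are reduced to $\mathrm{GL}_2(E)$ acting on Hermitian matrices, or to $\mathrm{SL}_2(E)$ acting on those of determinant one.

Here we use Hironaka's spherical functions [Hi]. Let $y=\mathrm{diag}(1,\varpi^j)$ with $j\geq0$, and put $x=q^{-s-1}$. Splitting $\mathbb P^1(E)$ into $(1:\mathcal O)$ and $(\mathfrak p:1)$ and summing geometric series gives
$$\int_{\mathrm{GL}_2(\mathcal O)}|(k\cdot y)_{11}|_F^s\,dk=\frac{1+x/q}{(1+q^{-2})(1-x^2)}\Big[1-\frac xq+(-x)^j\Big(x-\frac1q\Big)\Big].$$
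Multiply this integral by an unramified character of $\det y$. The result is a spherical Hecke eigenfunction for $\mathrm{Re}\,s>0$. By the formula, it remains one for $|x|=1$, $x\ne\pm1$. At such a parameter the universal spherical module is the irreducible principal series. So the eigenfunction comes from a map $\ell$ to that principal series.

The volume of $I\cdot t_\mu$ is proportional to $q^{\mu_1-\mu_2}$. Hence the pairing of $\ell(\phi_\mu)$ with the spherical vector is a nonzero multiple of
$$\epsilon^{\mu_1+\mu_2}\big[(1-x/q)(-x)^{-\mu_1}+(x-1/q)(-x)^{-\mu_2}\big],$$
where $\epsilon$ can be prescribed. For $\mathrm{SL}_2$, put $\mu_2=-\mu_1$. No $\vartheta$-eigenvector is orthogonal to the spherical vector, since each generates the Iwahori-fixed vectors under the finite Hecke algebra.

So for each $\xi$ we have a map with exponents exactly $\{\xi,\sigma\xi\}$. By the first paragraph applied to $M$, these maps form a basis. This proves the stability. ∎

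### 2.4. Test functions at the regular place

Put $r=t_{-\rho'}w_0\in R$, and fix representatives $e>0$ of $\Lambda/2\Lambda$. For $\lambda\in\Lambda$ sufficiently far inside the positive chamber, define
$$\Psi_\lambda=\sum_e\phi_{\lambda-e}\otimes\mathsf W^{-1}\phi_e,\qquad
\Psi'_\lambda=\sum_{\mu\in\nu^{-1}(\lambda-2\rho)/2\ker\nu}\phi_\mu\otimes1_{I\cdot r}.$$
The representatives $\mu$ are chosen far inside the positive chamber. These are real functions on $X\times X$ and $Y\times R$. Let $\mathcal C_\lambda$ be the set of polynomials $\prod(t-a_i)(t-a_i^{-1})$ with $a_i\in\varpi^{-\lambda_i}\mathcal O_F^\times$. For these, $T_p=\mathrm U(1)^n$, so each fibre has $2^n$ rational orbits.

**Lemma 2.5.** *Both functions are supported above $\mathcal C_\lambda$. On every orbit there, their orbital integrals equal $(-q)^{-|\lambda|}$ times a constant. After rescaling all $\Psi'_\lambda$ by one constant, the $\star$-products of $(z^2\otimes1)\Psi_\lambda$ and $(z'^2\otimes1)\Psi'_\lambda$ match.*

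*Proof.* The polynomial attached to a pair is read from
$$u(x_1,x_2)=x_1x_2^{-1},\qquad u(y,r')=y\,{}^tr'\,\bar y^{-1}r'^{-1}.$$
These elements transform by conjugation. They are inverted by the involutions attached to both members of the pair.

Let $(x_1,x_2)$ be $(t_{\lambda-e},t_{-e})$ or $(t_\mu,r)$. Then $u_0=u(x_1,x_2)$ is diagonal, with strictly decreasing absolute values. For $k\in U(\mathcal O)T(\mathcal O)$ and $a,a'>0$,
$$kt_ak^*t_{a'}=k\,t_{a+a'}(t_{-a'}k^*t_{a'})\in It_{a+a'}I .$$
Also $u(y,r)=(yt_{\rho'})(w_0\bar y^{-1}w_0\,t_{\rho'})$ is a product of two such expressions. By (2.1), $u$ therefore maps $Ix_1\times Ix_2$ into $Iu_0I$.

Every element of $Iu_0I$ is $I$-conjugate into $T(\mathcal O)u_0$. Indeed, the conjugation map from $I/T(\mathcal O)\times T(\mathcal O)u_0$ is injective with Jacobian $[Iu_0I:I]$, so its compact image has full measure.

If $u\in T(\mathcal O)u_0$, the two inversion relations force Hermitian members of the pair to be diagonal and a member of $R$ to be antidiagonal. So every pair in $Ix_1\times Ix_2$ is $I$-conjugate into $T(\mathcal O)x_1\times T(\mathcal O)x_2$. An element carrying one such monomial pair to another lies in $T$, hence in $T(\mathcal O)$. Thus the integral of $1_{Ix_1}\otimes1_{Ix_2}$ over the group is $\mathrm{vol}(I)$ on each orbit meeting its support.

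For fixed $p\in\mathcal C_\lambda$, the $T$-orbits of these monomial pairs are classified by $e$ modulo $2\Lambda$, or by $\mu$ modulo $2\ker\nu$. Each of the $2^n$ orbits therefore occurs once. Finally, by (2.2), applying $\vartheta_a\otimes1$ changes $\lambda$ by $2a$ on the first side and by $2\nu(a)$ on the second. ∎

For two maps $\ell,\ell'$ to a unitary representation, write $\langle\ell,\ell'\rangle(\Phi_1\otimes\Phi_2)=\langle\ell\Phi_1,\ell'\Phi_2\rangle$.

**Lemma 2.6.** *(i) In Lemma 2.4, $\langle\ell^d,\ell^{d'}\rangle(\Psi_\lambda)$ vanishes for $d\neq d'$. For $d=d'$ it equals $\sum_{\xi\in d}\kappa(\xi)\xi(\lambda)$, with every $\kappa(\xi)\ne0$.*

*(ii) Let $\Pi$ be an irreducible unitary representation of $G'$ with $z'(\Pi)\ne0$. Let $\ell:C_c^\infty(Y)\to\Pi$ and $\ell':C_c^\infty(R)\to\Pi$ be equivariant. Then $\langle\ell,\ell'\rangle(\Psi'_\lambda)=\sum_\xi\kappa'(\xi)\xi(\lambda)$, over the exponents of $\ell$ that lie in $\hat T$. If the parameter of $\Pi$ is regular and $\ell'\ne0$, then every such $\kappa'(\xi)$ is nonzero.*

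*Proof.* (i) For dominant $a$, additivity of lengths gives $[It_aI]\mathsf W=\mathsf W[It_{-a}I]$. Hence $\vartheta_a$ is self-adjoint for the nondegenerate form $\langle\cdot,\mathsf W^{-1}\cdot\rangle$ on $\pi^I$. This form pairs the $\chi$-eigenline perfectly with the $\chi^{-1}$-eigenline, and trivially with the others. Expanding both factors and summing over $e$ gives
$$\langle\ell,\ell'\rangle(\Psi_\lambda)=2^n\sum_\xi\xi(\lambda)\,\langle\ell_\xi,\mathsf W^{-1}\ell'_{\xi^{-1}}\rangle .$$
Since $\xi^{-1}\in W\xi$, Lemma 2.4 gives the claim.

(ii) For dominant $a$, (2.1) gives $\vartheta_a^*1_{I\cdot r}=q^{-2|a|}1_{I\cdot(t_{-a}\cdot r)}$. This depends only on $\nu(a)$. So $\langle\ell_\xi,\ell'1_{I\cdot r}\rangle=0$ unless $\xi^2$ is trivial on $\ker\nu$. The sum over $\mu$ then retains exactly the $\xi$ that are trivial on $\ker\nu$.

For nonvanishing, consider the Jacquet module of $C_c^\infty(R)$ along $U^+$. Its orbit pieces are indexed by involutions $\sigma\in S_N$, and $t_a$ acts trivially on a piece when $\sigma a=a$. A regular element of $\hat T$ can therefore occur only in the open piece, $\sigma=w_0$. The $T(\mathcal O)$-fixed part of that piece is generated by $1_{I\cdot r}$. As $\ell'$ is surjective, $\ell'1_{I\cdot r}$ pairs nontrivially with the $\xi^2$-eigenline. ∎

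### 2.5. Periods on $\mathrm{GL}_N$

For $Z=X$, $Y$ or $R$ and $\Phi\in C_c^\infty(Z(\mathbb A))$, put $\Theta_\Phi(g)=\sum_{x\in Z(F)}\Phi(g^{-1}\cdot x)$. This function has uniform moderate growth.

Let $\psi_w$ and its base change $\Pi_w$ be generic and unitary, with trivial central characters. Feigon, Lapid and Offen [FLO, Theorem 12.4] attach to $\psi_w$ a nonzero family of unitary periods on the Whittaker model $\mathcal W(\Pi_w)$. Its adjoint is a nonzero equivariant map
$$\alpha_{\psi_w}:C_c^\infty(Y(F_w))\longrightarrow\mathcal W(\Pi_w).$$
We twist their labelling by $\eta^{n+1}$, so that the sign character on diagonal forms is $\prod_i\eta(y_i)^{n+1-i}$. Trivial central character then corresponds to invariance under scalars. At $v$, this is the sign used in $\phi_\mu$.

If $\Pi_w$ is $H'(F_w)$-distinguished, let $\beta_w\ne0$ be its Flicker–Rallis form, given by integration over the mirabolic subgroup. Put
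$$J_{\psi_w}=\beta_w\circ\alpha_{\psi_w}\neq0 .$$

We use the following known results. The letter $C$ denotes nonzero constants as in Theorem 1.4, and $L^{S,*}$ denotes a leading coefficient. In (c) and (d), all data are unramified outside $S$. There $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_m$ is induced from distinct unitary cuspidal representations, along $P=MU_P$, and has trivial central character.

**Theorem 2.7.**

*(a) [Ra, Theorem A] An isobaric representation of $\mathrm{GL}_N(\mathbb A_E)$ is determined by its components at almost all places of degree one over $F$.*

*(b) [Ch] For $\Phi$ on $R(\mathbb A)$, the function $\Theta_\Phi$ is a countable sum of integrals, over real vector spaces, of unitary Eisenstein series induced from discrete representations. The expansion is equivariant in $\Phi$ and converges absolutely, with a majorant of moderate growth. In a zero-dimensional term with cuspidal inducing representation, every factor has a nonzero Flicker–Rallis period.*

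*(c) [Fl], [BCZ, Theorems 4.3.3.1 and 6.2.6.1] The Flicker–Rallis period of $\Pi_i$ is nonzero exactly when $L^S(s,\Pi_i,\mathrm{As})$ has a pole at $1$. Suppose this holds for every $i$. For a Schwartz function $\Theta$ on $[G']$, define $\Theta_\Pi\in\Pi$ by $\langle\Theta_\Pi,\varphi\rangle=\int\Theta\,\overline{E(\varphi,0)}$, and view it in the Whittaker model. The part of $\int_{[H']}\Theta$ with the cuspidal support of $\Pi$ is*
$$C\,L^{S,*}(1,\Pi,\mathrm{As})\,\big(\otimes_{w\in S}\beta_w\big)(\Theta_\Pi).$$

*(d) [FLO, in particular Theorems 10.2 and 12.4] For $\Phi$ on $Y(\mathbb A)$, take the part of the constant term of $\Theta_\Phi$ along $P$ that comes from $Y\cap M$. Pair it with a section $\varphi_s$ of $\Pi$, for $\mathrm{Re}\,s\gg0$. This open period vanishes unless every $\Pi_i$ is a base change. In that case its continuation to $s=0$ is represented by the Whittaker function*
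$$\frac{C}{L^{S,*}(1,\Pi\times\Pi^\vee)}\sum_\psi L^S(1,\psi\times\psi^\vee\otimes\eta)\bigotimes_{w\in S}\alpha_{\psi_w}(\Phi_w).$$
*The sum is over the isobaric $\psi$ with trivial central character and $\psi_E=\Pi$. If $\Pi_v$ is unramified with regular parameter, the exponents of $\alpha_{\psi_v}$ are the orderings of $c_v(\psi)$.*

The denominator in (d) converts Petersson products into Whittaker products [BCZ, §8.1]. The last assertion restates the description in [FLO] of $\alpha_{\psi_v}$, in each principal series model, as a normalized open period.

## 3. Proof of Theorems 1.3–1.5

We first prove convergence and compare the geometric sides.

**Lemma 3.1.** *If $\Phi_v\in z_0C_c^\infty(X_v)^I$, then $\Theta_\Phi$ and its derivatives decrease rapidly. The same holds for $Y$ and $z'_0$. In that case $\int\Theta_\Phi\overline{E(\varphi,s)}$ is the open period of Theorem 2.7(d).*

*Proof.* The constant term along $P$ is a sum, over $U_P(F)$-orbits of rational points $x$, of products of local integrals over $U_P\cdot x$. By Lemma 2.3, only points in the open geometric $P$-orbit contribute. Once rapid decay is known, the last assertion follows by unfolding.

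Let $P$ be maximal. The open orbit is the nonvanishing locus of a function $\Delta$ with $\Delta(g\cdot x)=\chi(g)^{-1}\Delta(x)$ for $g\in P$, where $|\chi|$ is a positive power of $\delta_P$. On $X$, take the reduced norm of the matrix $(\langle x\bar e_i,e_j\rangle)$, where $(e_i)$ is a basis of the isotropic subspace fixed by $P$. If $D_E$ is split, use the determinant in the symplectic space instead. On $Y$, take $d_j^N/\det^j$, with $d_j$ a leading minor.

For a contributing $x$, the product formula gives $|\Delta(x)|=1$. Since $\Phi$ has compact support, the constant term vanishes when $\delta_P(g)$ is large.

Now let $g$ tend to infinity in a Siegel set. Choose $P$ corresponding to the simple root that is largest on $g$. The constant term along $P$ eventually vanishes, and approximation by constant terms [MW1, I.2.10] gives rapid decay. ∎

**Lemma 3.2.** *Suppose that $\Phi$ on $X(\mathbb A)$ and $\Phi'$ on $Y(\mathbb A)$ match at every place, and that at $v$ they are the matching functions of Lemma 2.5. Then*
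$$\int_{[H]}\Theta_\Phi=\int_{[H']}\Theta_{\Phi'} .$$

*Proof.* Only finitely many $p\in\mathcal C(F)$ meet the supports. They are separable, and $T_p$ is anisotropic at $v$. Both integrals therefore converge absolutely. Each is a sum of orbital integrals weighted by $\mathrm{vol}([T_p])$.

Fix $p$, and let $\mathfrak E$ be the dual of the finite group $\hat T_p^{\,\mathrm{Gal}(\bar F/F)}$. The torus $T_p$ is a product of restrictions of quadratic norm-one tori, so it satisfies the Hasse principle. For each of $X_p$ and $Y_p$, there is an obstruction map from the adelic orbits to $\mathfrak E$ whose zero fibre is the set of rational orbits.

- For $X_p$, a global Cayley transform identifies the fibre with a stable class in $H$, and this is [Ko, Theorem 6.6].
- For $Y_p$, it is Tate–Nakayama duality, because $T_p\to H'$ lifts to $\mathrm{GL}_N$ and $Y_p(F)\ne\emptyset$. To construct a point, let $p'$ be the Cayley transform of $p$ and add a line to the form $\mathrm{tr}((1+t)f(t)g(t^{-1}))$ on $F[t]/(p')$.

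The group $H^1(F_v,T_p)$ permutes the orbits at $v$ simply transitively, compatibly with the obstruction. It surjects onto $\mathfrak E$, since $T_p$ is anisotropic at $v$. The orbital integrals at $v$ are all equal, so every fibre of the obstruction map contributes the same amount. The contribution of $p$ is thus
$$\mathrm{vol}([T_p])\,|\mathfrak E|^{-1}\prod_wSO(p,\Phi_w)$$
on both sides. ∎

We divide the rest of the proof into four steps:

- separation of Hecke eigenvalues, see (A);
- the spectral side for $G'$, see (B);
- the spectral side for $G$, see (C);
- deduction of the theorems, see (D).

**(A).** Fix $S$ and put $S'=S\setminus\{v\}$. Take factorizable $\Phi_1,\Phi_2$ on $X_{S'}$, and choose $\Phi'_w$ matching $\Phi_{1,w}\star\Phi_{2,w}$. Complete these data by Lemma 2.5 at $v$ and by $\mathbf 1$ outside $S$. Call the resulting function on $Y(\mathbb A)$ $\Phi'_\lambda$.

Let $\mathsf T$ be a spherical Hecke operator of $G'$ at the split places outside $S$. Lemmas 2.2, 3.1 and 3.2 give
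$$\sum_e\big\langle b(\mathsf T)\Theta_{z\phi_{\lambda-e}\otimes\Phi_1},\ \Theta_{z\mathsf W^{-1}\phi_e\otimes\Phi_2}\big\rangle_{L^2([G])}=\int_{[H']}\mathsf T\,\Theta_{\Phi'_\lambda}.\tag{3.1}$$
Here we have moved one factor $z$ across the inner product. We have also unfolded the second theta series, using the Hasse principle for $H$.

Let $\Omega$ be the product, over these split places, of the compact sets of Satake parameters coming from unitary representations of $G'$ or $G$. The Satake transforms of the $\mathsf T$ form a self-adjoint algebra separating points. So they are dense in $C(\Omega)$.

By the spectral theorem, the left side of (3.1) is integration against a finite complex measure on $\Omega$. The right side is a finite sum of pairings of a rapidly decreasing theta series of $Y$ with a theta series of $R$. By Theorem 2.7(b), it is also such a measure. The two measures are therefore equal. Their masses at a point $c\in\Omega$ give an identity
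$$\mathcal I_c(\lambda)=\mathcal J_c(\lambda).$$
In a positive-dimensional Eisenstein family, the parameters with eigenvalue $c$ form a set of measure zero. Hence only discrete terms occur in this identity.

**(B).** By Theorem 2.7(a), all terms of $\mathcal J_c$ belong to one irreducible representation $\Pi$ induced from a discrete representation. They vanish if $z'(\Pi_v)=0$. By Lemma 2.6(ii),
$$\mathcal J_c(\lambda)=\sum_{\xi\in\mathcal X}\mathcal J_{c,\xi}\,\xi(\lambda),$$
where $\mathcal X\subset\hat T$ is the finite set of $\xi$ whose square gives the parameter of $\Pi_v$. This set does not depend on the test functions. If there is no such $\Pi$, take $\mathcal X=\emptyset$.

Fix $\xi\in\hat T$ with $\xi^2$ regular, and suppose $\mathcal J_{c,\xi}\ne0$. Then $\Pi_v$ is the tempered principal series with parameter $\xi^2$. So the factors $\Pi_i$ are cuspidal and distinct. By Theorem 2.7(b),(c), their Asai $L$-functions have poles, and they are conjugate self-dual.

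By Lemma 3.1 and Theorem 2.7(d), $\Pi=\psi_E$ for some $\psi=\boxplus\tau_i$ with trivial central character and $\xi\in c_v(\psi)$. This $\psi$ is unique. Indeed, twisting some of the $\tau_i$ by $\eta$ negates some of the eigenvalues of $c_v(\psi)$, and these eigenvalues have distinct squares.

We claim that $\psi$ is a parameter. Each $\Pi_i$ is Galois invariant and conjugate self-dual, so $\tau_i^\vee$ is $\tau_i$ or $\tau_i\otimes\eta$. In the second case, an eigenvalue $a$ of $c_v(\tau_i)$ gives the eigenvalue $-a^{-1}$. But $a^{-1}$ is also an eigenvalue of $c_v(\psi)$, since $\xi\in\hat T$. This contradicts regularity. Hence $\tau_i$ is self-dual, and in
$$L^S(s,\Pi_i,\mathrm{As})=L^S(s,\tau_i,\mathrm{Sym}^2)\,L^S(s,\tau_i,\wedge^2\otimes\eta)$$
the last factor is finite and nonzero at $1$, by the theorems of Jacquet–Shalika and Shahidi. This proves the claim.

Conversely, let $\psi$ be any $v$-regular parameter unramified outside $S$. Regularity gives $\tau_i\not\cong\tau_j\otimes\eta$ for all $i,j$. So the factors of $\psi_E$ are cuspidal and distinct, and their Asai $L$-functions have poles. Thus Theorem 2.7(c),(d) applies to $\Pi=\psi_E$. The $L$-factors combine to
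$$\frac{L^{S,*}(1,\Pi,\mathrm{As})\,L^S(1,\psi\times\psi\otimes\eta)}{L^{S,*}(1,\Pi\times\Pi^\vee)}=\frac{L^S(1,\psi,\wedge^2\otimes\eta)}{L^S(1,\psi,\wedge^2)}=:\mathcal L^S(\psi)\neq0 .$$

To summarize, $\mathcal J_{c,\xi}=0$ unless $c=c(\psi_E)$ and $\xi\in c_v(\psi)$ for such a parameter $\psi$. In that case Lemma 2.6(ii), applied to $\alpha_{\psi_v}$ and $\beta_v^\vee$, gives
$$\mathcal J_{c,\xi}=C\,z(\xi^2)^2\kappa'(\xi)\,\mathcal L^S(\psi)\prod_{w\in S'}J_{\psi_w}(\Phi'_w),\qquad\kappa'(\xi)\ne0.\tag{3.2}$$

**(C).** Write $\mathcal I_c(\lambda)=\sum_\pi\mathcal I_\pi(\lambda)$, over an orthogonal decomposition of the discrete spectrum with eigenvalue $c$. A term vanishes if $z_0(\pi_v)=0$. Otherwise, by (2.2), it is a finite sum of characters $\xi(\lambda)$ with $\xi^2$ the parameter of $\pi_v$.

The sum over $\pi$ may be infinite, so extracting a coefficient needs an argument. Let $\partial$ be a constant-coefficient difference operator in $\lambda$ that kills every $\xi\in\mathcal X$. Then $\partial\mathcal I_c=0$ for all $\Phi_1,\Phi_2$. Replace $\Phi_1$ by its convolutions with test functions on $G(F_{S'})$. The isotypic projections lie in the von Neumann algebra generated by these convolutions. Hence $\partial$ kills the part of $\mathcal I_c$ with any prescribed $\pi_{S'}$.

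That part is a finite sum, by finite dimensionality of spaces of automorphic forms. So it involves only characters in $\mathcal X$. A single difference operator now extracts the coefficient of a given $\xi$ from all these parts simultaneously.

Take $\xi^2$ regular and put $d=W\xi$. If $\pi$ contributes to this coefficient, then $\pi_v$ is the tempered principal series with parameter $\xi^2$. Such a $\pi$ is cuspidal: a residual representation has a cuspidal exponent with nonzero real part, so its unramified components are not tempered.

The projection of $\Theta_\Phi$ to $\pi$ is $\mathcal P^\vee\Phi$. By Lemma 2.4, it decomposes uniquely as
$$\mathcal P^\vee=\sum_{d'}\ell^{d'}\otimes\ell_{\pi,d'} .$$
This defines a decomposition $\mathcal P=\sum_{d'}\mathcal P_{d'}$ into invariant forms, whose nonzero terms are linearly independent. By Lemma 2.6(i), the coefficient identity is
$$z(\xi^2)^2\kappa(\xi)\sum_\pi\langle\ell_{\pi,d}\Phi_1,\ell_{\pi,d}\Phi_2\rangle=\mathcal J_{c,\xi}.\tag{3.3}$$
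For $\Phi_1=\Phi_2$, every term of the sum is nonnegative.

**(D).** *The local forms.* Let $\psi$ be a $v$-regular parameter, and let $\Phi'_w$ have zero stable orbital integrals, where $w\ne v$. Apply (3.2) and (3.3) to the split group with $\Phi_{1,w}=0$. At the other places of $S'$, use Lemma 2.2 to choose data on which $J$ is nonzero. We get $J_{\psi_w}(\Phi'_w)=0$. So for every $H$ we may define
$$B_{\psi_w}(\Phi_1,\Phi_2)=
\begin{cases}
J_{\psi_w}(\Phi'),\ \text{ with }\Phi'\text{ matching }\Phi_1\star\Phi_2,&w\neq v,\\[2pt]
\kappa'(\xi)\kappa(\xi)^{-1}\langle\ell^d\Phi_1,\ell^d\Phi_2\rangle,&w=v,
\end{cases}\tag{3.4}$$
where $d=c_v(\psi)$ and $\xi\in d$ is fixed. These forms are $G(F_w)$-invariant, because the orbital integrals of $\Phi_1\otimes\overline{\Phi_2}$ are.

*Proof of Theorem 1.4.* Suppose $\mathcal P_d\ne0$ on $\pi$. For large $S$ and suitable $\Phi_1=\Phi_2$, the left side of (3.3) is nonzero. By (B), $d=c_v(\psi)$ for a descent $\psi$, which is unique by (B) and Theorem 2.7(a). Putting $\mathcal P_\psi=\mathcal P_{c_v(\psi)}$ proves (i).

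The same argument shows that every $\pi$ contributing to (ii) has eigenvalue $c(\psi_E)$ at all split places outside $S$. So (ii) follows from (3.2)–(3.4). ∎

*Proof of Theorem 1.3.* Suppose that $B_{\psi_w}\ne0$ for all $w\in S$. By Theorem 1.4(ii), their tensor product is a nonzero multiple of a positive semidefinite form. Fixing all variables but one shows that each factor is such a multiple. Let $\mathcal H_w$ be its Hilbert space.

The formula identifies $\widehat\bigotimes_{w\in S}\mathcal H_w$ with the closure of the image of $\bigoplus_\pi\mathcal P_\psi^\vee$. Therefore the representations $\otimes_{w\in S}\pi_w$ with $\pi_w\in\Sigma(\psi_w)$ are exactly the $S$-components of the cuspidal representations contributing to that sum.

If (i) holds, then $\mathcal P_\psi\ne0$ on $\pi$ for some descent $\psi$. So $\pi$ contributes for every large $S$, and (ii) follows.

Suppose that (ii) holds, and choose $S$ outside which $\pi$ and $\psi$ are unramified. For each finite $S_1\supset S$, we obtain a distinguished cuspidal $\pi'$ with descent $\psi$, unramified outside $S_1$, such that $\pi'_{S_1}\cong\pi_{S_1}$. All these $\pi'$ are unramified outside $S$ and have the same $S$-component. They therefore fall into finitely many isomorphism classes. One class occurs for an exhausting sequence of sets $S_1$, and it must be the class of $\pi$. ∎

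*Proof of Theorem 1.5.* By Theorem 1.4(ii), it suffices to show that every $B_{\psi_w}$ is nonzero. This is clear at $v$. Where $D$ is split, it follows from Lemma 2.2 and $J_{\psi_w}\ne0$.

Where $D$ ramifies, use the function $\Psi'_\lambda$ at $w$. By Lemma 2.6(ii), $J_{\psi_w}$ is nonzero on its $\star$-product for some $\lambda$. Elliptic stable classes occur in every inner form [Ko, §10]. So, by a Cayley transform, each $p\in\mathcal C_\lambda$ occurs in $X_w$. The map $X_w\to\mathcal C(F_w)$ is a submersion above this compact open set. Hence a matching function on $X_w$ exists, and $B_{\psi_w}\neq0$. ∎

The following consequence is the only statement that uses Arthur's classification [Ar].

**Corollary 3.3.** *Let $H=\mathrm{Sp}_{2n}$ and let $\psi$ be a $v$-regular parameter. Suppose that $\mathrm{PGSp}_{2n}(F_w)$ acts transitively on the local packet of $\psi_E$ at each non-split place $w$. Then a member $\pi$ of the global packet of $\psi_E$ is cuspidal and distinguished if and only if $\pi_w$ has the form $\sigma\boxtimes\sigma^\vee$ at every split place.*

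*Proof.* By the proofs above, each $\Sigma(\psi_w)$ is nonempty. Its members are components of cuspidal representations, whose Arthur parameter is $\psi_E$ by Theorem 2.7(a). So it lies in the local packet. It is stable under $\mathrm{PGSp}_{2n}(F_w)$, because stable orbital integrals are.

At a split place, $J_{\psi_w}$ is a nonzero multiple of the twisted character of $\psi_w$. Arthur's character identity then shows that $\Sigma(\psi_w)$ consists of all $\sigma\boxtimes\sigma^\vee$ with $\sigma$ in the packet of $\psi_w$. Now Theorem 1.3 gives sufficiency. Necessity holds because $\pi_w$ must be $H(F_w)$-distinguished. ∎

We collect these local packets in a table, for $H=\mathrm{Sp}_{2n}$ and again using [Ar].

| place $w$ | $\Sigma(\psi_w)$ |
|---|---|
| split in $E$ | all $\sigma\boxtimes\sigma^\vee$ with $\sigma$ in the packet of $\psi_w$ |
| real, with $E_w=\mathbb C$ | the unique member of the local packet of $\psi_E$ |
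| inert, with $\psi_w$ unramified | the whole local packet of $\psi_E$ |
| any other non-split place | a nonempty union of $\mathrm{PGSp}_{2n}(F_w)$-orbits in that packet |

In the third row the packet has at most two members, and a similitude with multiplier $\varpi$ permutes them transitively. So the hypothesis of Corollary 3.3 concerns only the non-split finite places where $E$ or $\psi$ ramifies.

*Remark 3.4.* Let $F$ be totally real, and let $\psi$ have regular integral infinitesimal character. Then for all but finitely many $E$, the parameter $\psi$ is $v$-regular at infinitely many inert places $v$.

Indeed, $\psi$ has an $\ell$-adic Galois representation with distinct Hodge–Tate weights, and it is tempered at almost all places [Cl]. By Sen's theorem, the identity component of the Zariski closure of the image contains a cocharacter with $N$ distinct weights. Its elements whose squares have distinct eigenvalues therefore form a dense open set. Let $F_0$ be the field cut out by the component group. If $E\not\subset F_0$, the elements of $\mathrm{Gal}(\bar F/F_0)$ with $\eta=-1$ have dense image in the identity component. Chebotarev's theorem gives the claim.
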